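# On counting sign changes of cosine polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a question of Littlewood: how few zeros can $\sum_{n\in A}\cos nt$ have in a period, when $A$ is a set of $N$ nonnegative integers? We show that every such sum changes sign at least $c\sqrt{\ln N}/(\ln\ln N)^{5/2}$ times. This improves exponentially on the best earlier bound known to us, which is $(\ln\ln N)^{1+o(1)}$. The same bound holds for cosine polynomials of degree $N$ with coefficients $\pm1$. The main tool is the frequency-independent annihilating filter that Juditsky and Nemirovski used to detect harmonic oscillations. The exact order of growth in Littlewood's problem remains open.

## 1. Introduction

The subject of this paper is the following extremal problem. To a set $A$ of $N$ nonnegative integers we attach the polynomial
$$f_A(t)=\sum_{n\in A}\cos nt ,$$
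and we denote by $Z(N)$ the least number of zeros that $f_A$ can have in a period. How fast does $Z(N)$ grow?

Littlewood [12, Problem 22] suggested that $Z(N)$ is not much less than $N$. Borwein, Erdélyi, Ferguson and Lockhart [5] disproved this. The best upper bound we know of, $O((N\ln N)^{2/3})$, is due to Juškevičius and Sahasrabudhe [8] and to Konyagin [11].

Lower bounds have been much weaker. After a first step by Borwein and Erdélyi [4], it was shown that $Z(N)\to\infty$ by Erdélyi (see [6]) and by Sahasrabudhe [15]. The latter obtained the rate $(\ln\ln\ln N)^{1/2-o(1)}$, and Erdélyi [6] raised the exponent to $1-o(1)$. Bedert [2] then proved $Z(N)\ge(\ln\ln N)^{1+o(1)}$. For reciprocal polynomials with coefficients $\pm1$, Bedert [1] proved that the number of unimodular zeros tends to infinity, again at an iterated-logarithmic rate.

Our approach is as follows.

> Treat the coefficients of $f_A$ as a signal, and its $d$ sign changes as nuisance frequencies. Remove these frequencies by a filter whose gain is bounded by an absolute constant. The output has a Fourier transform with small $L_1$ norm, and it marks the places where the signal stops being periodic. It follows that these places occupy only about $d^2$ dyadic scales. At any other scale, the polynomial is forced to change sign again.

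The main result (Theorem 3.1) is that, for large $N$,
$$Z(N)\ \ge\ c\,\frac{\sqrt{\ln N}}{(\ln\ln N)^{5/2}}. \tag{!}$$

We add three comments.

**A.** The bound (!) is a power of $\ln N$, where the earlier bounds were powers of iterated logarithms. It does not determine the order of $Z(N)$.

**B.** The general scheme goes back to [4, 6, 15, 2]. One multiplies $f_A$ by a polynomial vanishing at the sign changes, bounds the $L_1$ norm of the product, and deduces that the coefficients are piecewise periodic. The multiplier of least degree can have norm $2^d$, which is the obstacle to polynomial dependence on $d$.

We take the remedy from Juditsky and Nemirovski [7, Lemma 6.1 and its proof]. If the degree is allowed to be of order $d^2\ln d$, there is a polynomial with constant term $1$, with any $d$ prescribed zeros on the circle, and with bounded uniform norm. We use all three properties. The zeros remove the periodic stretches exactly, the constant term makes the end of a stretch visible, and the norm controls the $L_1$ estimate.

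**C.** We also use an integer counterpart of this filter, found by the pigeonhole argument of Siegel's lemma. Scales are counted by Rudin's inequality, a standard device for polynomials of small $L_1$ norm (see, e.g., [3]). The proof for coefficients $\pm1$ ends by comparing two periodic stretches, in the spirit of [1].

Section 2 describes the two problems we treat, and Section 3 states the bounds. Section 4 explains why the hypotheses are needed. The proofs are in Section 5 and the Appendix.

## 2. Problem description

For a finitely supported sequence $a=\{a_n\}_{n\in\mathbf Z}$, put
$$\hat a(t)=\sum_n a_ne^{int},\qquad t\in\mathbf T=\mathbf R/2\pi\mathbf Z .$$
Let $\mathcal A_N$ be the set of even sequences with values in $\{0,\pm1,\pm2\}$ that have at least $N$ and at most $2N+1$ nonzero terms. For $a\in\mathcal A_N$ the function $\hat a$ is real. We write $\operatorname{sc}(a)$ for the number of points of $\mathbf T$ at which it changes sign, and we seek lower bounds on $\operatorname{sc}(a)$ in two cases.

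$(P_1)$ The sequence $a\in\mathcal A_N$ is nonnegative. This includes Littlewood's problem, since $2f_A=\hat a$ for such a sequence.

$(P_2)$ The sequence $a\in\mathcal A_N$ satisfies $a_n=\pm1$ for $1\le|n|\le N$ and $a_n=0$ for $|n|>N$. This includes the polynomials $2\sum_{n=0}^N\pm\cos nt$. It also includes $e^{-iNt}P(e^{it})$ for every reciprocal polynomial $P$ of degree $2N$ with coefficients $\pm1$.

## 3. Lower bounds on the number of sign changes

**Theorem 3.1.** *There are absolute constants $c>0$ and $N_0$ such that, for $N\ge N_0$, every sequence in problem $(P_1)$ satisfies*
$$\operatorname{sc}(a)\ \ge\ c\,\sqrt{\ln N}\,(\ln\ln N)^{-5/2}. \tag{1}$$
*In particular, (!) holds.*

**Theorem 3.2.** *The bound (1) also holds in problem $(P_2)$. In particular, a reciprocal polynomial of degree $2N\ge 2N_0$ with coefficients $\pm1$ has at least $c\sqrt{\ln N}(\ln\ln N)^{-5/2}$ distinct zeros on the unit circle.*

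## 4. Limits of the bounds

No such bound holds on the whole of $\mathcal A_N$. A telescoping sum gives the classical identity
$$\sum_{k=0}^{N-1}(-1)^k\cos(2k+1)t=\frac{1-(-1)^N\cos 2Nt}{2\cos t}.$$
The numerator is nonnegative, so this polynomial changes sign only twice. Replacing $t$ by $t/2$ shows that a bound on sign changes also fails for reciprocal $\pm1$ polynomials of odd degree. For those, [1] has to count zeros rather than sign changes, and we do not improve on it.

## 5. Proofs

### 5.1. Preliminaries

**Notation.** The letters $C,c$ and the symbol $O(\cdot)$ refer to absolute constants. We assume throughout that $N$ is large, and set
$$\Lambda=\ln N,\qquad \ell=\ln\Lambda .$$
Norms $\|\cdot\|_r$ on $\mathbf T$ refer to the normalized Lebesgue measure. A polynomial $w(\zeta)$ is identified with the function $w(e^{it})$. With the shift $(\Delta a)_n=a_{n-1}$, the sequence $w(\Delta)a$ has transform $w\hat a$.

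We use Bernstein's inequality $\|w'\|_\infty\le(\deg w)\|w\|_\infty$ and three other classical facts.

- **(F1)** [10, 13] If a trigonometric polynomial $G$ has $K\ge1$ nonzero coefficients, all of modulus at least $1$, then $\|G\|_1\ge c\ln K$.
- **(F2)** [14] If $k_1,\dots,k_J$ are positive integers with $k_{j+1}\ge2k_j$, and $|b_j|=1$, then $\|\sum_jb_je^{ik_jt}\|_r\le C\sqrt{rJ}$ for all $r\ge2$.
- **(F3)** (Salem–Zygmund; see [9, Ch. 6]) For $L\ge2$, at least half of the $2^L$ polynomials $\sum_{k<L}\pm\zeta^k$ have uniform norm at most $C\sqrt{L\ln L}$.

Both theorems rest on the following description of sequences with few sign changes.

**Proposition 5.1.** *Let $a\in\mathcal A_N$ and $\operatorname{sc}(a)\le d$, where $1\le d\le\sqrt\Lambda/\ell^2$. Put $L=\lceil 11d\ell\rceil$, so that $L\le\sqrt\Lambda$. There exist an integer $Q$ with $\Lambda^2\le Q\le\exp(Cd\ell^2)$, finite sets $\Omega\subset\mathbf T$ and $E\subset\mathbf Z$, and a shift-invariant family of integer sequences, called patterns, with the following properties.*

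*(i) We have $0\in\Omega$ and $|\Omega|\le L$, and distinct points of $\Omega$ are at least $\Lambda^{-2}$ apart. Every pattern $x$ is bounded by $2$, has period at most $Q$, and has the form*
$$x_n=\sum_{\omega\in\Omega}\gamma_x(\omega)e^{-in\omega}.$$
*A pattern with $L$ consecutive zeros vanishes identically.*

*(ii) On every finite interval of integers disjoint from $E$, the sequence $a$ coincides with a pattern, except possibly at the first $Q$ points.*

*(iii) We have $|E|\le Q$. For every $m\in\mathbf Z$, the set $\{|n-m|:n\in E\}$ meets at most $Cd^2\ell^4$ of the intervals $[2^j,2^{j+1})$.*

**Proof.** Let $F=\hat a$, and let $S\subset\mathbf T$ be the set of its sign changes.

**1⁰.** We use the filter of [7] in the following form, proved in the Appendix.

**Lemma 5.1.** *For any $\nu\ge1$ points of the unit circle, there is a polynomial $h$ that vanishes at these points and satisfies*
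$$h(0)=1,\qquad\|h\|_\infty\le5,\qquad\deg h\le\nu\lceil(\nu+1)\ln(2\nu)\rceil .$$

**2⁰.** A polynomial that is small on $S$ removes most of the $L_1$ norm of $F$.

**Lemma 5.2.** *If $\deg w\le\Lambda^2$ and $|w|\le\Lambda^{-2}\|w\|_\infty$ on $S$, then*
$$\|wF\|_1\le C\sqrt d\,\ell\,\|w\|_\infty .$$

*Proof.* Write $\tilde v_n$ for the Fourier coefficients of a function $v$. Let $s$ be the step function with values $\pm1$ and jumps on $S$ such that $sF=|F|$. Then $|\tilde s_0|\le1$ and $|\tilde s_n|\le d/|n|$ for $n\neq0$. Since $a$ has at most $2N+1$ nonzero terms,
$$\|F\|_1=\sum_na_n\tilde s_{-n}\le Cd\Lambda\le C\Lambda^{3/2}. \tag{2}$$

Put $\delta=\Lambda^{-4}$. Let $v=s$ at the points whose distance from $S$ exceeds $\delta$, and $v=0$ elsewhere. This step function has at most $2d$ jumps, so $\|v(\cdot+1/X)-v\|_2^2\le Cd/X$ for $X\ge1$. For $X\le|n|<2X$ we have $|e^{in/X}-1|\ge c$. Parseval's identity and the Cauchy–Schwarz inequality give
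$$\sum_{X\le|n|<2X}|\tilde v_n|^2\le\frac{Cd}{X},\qquad\sum_{X\le|n|<2X}|\tilde v_n|\le C\sqrt d. \tag{3}$$

Let $u(t)$ be the average of $v$ over $[t-\delta,t+\delta]$. Then $|\tilde u_n|\le|\tilde v_n|\min\{1,1/(\delta|n|)\}$. Summing (3) over dyadic $X$ yields $\sum_n|\tilde u_n|\le C\sqrt d\,\ell$.

If $v(t')\ne0$, then $s$ is constant on $[t'-\delta,t'+\delta]$. Hence $uF\ge0$ everywhere. Moreover, $uF=|F|$ on the set $U$ of points whose distance from $S$ exceeds $2\delta$. Therefore
$$\frac1{2\pi}\int_U|F|\le\frac1{2\pi}\int_{\mathbf T}uF=\sum_na_n\tilde u_{-n}\le C\sqrt d\,\ell .$$
Outside $U$, Bernstein's inequality gives $|w|\le3\Lambda^{-2}\|w\|_\infty$. By (2), this part of the circle contributes at most $C\Lambda^{-1/2}\|w\|_\infty$ to $\|wF\|_1$. ∎

**3⁰.** We construct an integer filter. By (F3), at least $2^{L-1}$ polynomials $\sum_{k<L}\pm\zeta^k$ have norm at most $C\sqrt{L\ln L}\le C\sqrt d\,\ell$.

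The real and imaginary parts of their values on $S$ lie in $[-L,L]^{2|S|}$. Cover this cube by at most $(2L\Lambda^2+1)^{2d}\le e^{7d\ell}$ cubes of side $\Lambda^{-2}$. Since $2^{L-1}>e^{7d\ell}$, two of the polynomials fall in the same cube.

Take half their difference and divide it by the largest possible power of $\zeta$. We obtain a polynomial $p$ of degree $r<L$, with coefficients in $\{0,\pm1\}$, such that
$$p(0)=\pm1,\qquad1\le\|p\|_\infty\le C\sqrt d\,\ell,\qquad|p|\le\Lambda^{-2}\ \text{ on }S .$$
Lemma 5.2 gives $\|pF\|_1\le Cd\ell^2$. The nonzero polynomial $pF$ has integer coefficients. By (F1), the number $K$ of nonzero terms of $p(\Delta)a$ satisfies
$$K\le\exp(Cd\ell^2). \tag{4}$$

**4⁰.** Call a two-sided sequence $x$ a *pattern* if it takes values in $\{0,\pm1,\pm2\}$ and $p(\Delta)x=0$.

Any $r$ consecutive terms determine a solution of this recurrence in both directions. Hence every pattern is periodic, with period at most $5^r$, and a pattern with $L$ consecutive zeros vanishes.

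Let $\Omega$ consist of $0$ and of those $\omega$ for which $e^{i\omega}$ is both a root of unity and a root of $p$. Then $|\Omega|\le L$, and every pattern has the expansion stated in (i). If a root of unity of order $q$ is a root of $p$, then $\sqrt{q/2}\le\varphi(q)\le r$, where $\varphi$ is Euler's function. Thus $q\le2L^2$, and distinct points of $\Omega$ are at least $2\pi/(4L^4)\ge\Lambda^{-2}$ apart.

Set
$$R=5^L+\lceil\Lambda^2\rceil,\qquad Q=(K+1)R .$$
By (4), $Q$ obeys the stated bounds, and (i) is proved. We also note the following.

$(*)$ *If $p(\Delta)a$ vanishes on an interval $I$ of $R$ integers, then $a$ coincides with a pattern on $I$.*

Indeed, let $x$ be the two-sided solution of the recurrence that agrees with $a$ on $I$ and at the $r$ preceding points. Since $R>5^r$, two of the blocks $(a_{n-r+1},\dots,a_n)$, $n\in I$, coincide. So $x$ is periodic, and a full period lies in $I$. Thus all values of $x$ are values of $a$.

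**5⁰.** Apply Lemma 5.1 to the points $e^{it}$ with $t\in S\cup\Omega$. There are at most $2\sqrt\Lambda$ of them, so $D:=\deg h\le\Lambda^2<R$. Since $h$ vanishes on $\Omega$, we have $h(\Delta)x=0$ for every pattern $x$. Define
$$g=h(\Delta)a,\qquad E=\{n:|g_n|\ge1\}.$$

By $(*)$, $g_n=0$ unless $p(\Delta)a$ has a nonzero term in $[n-R+1,n]$. Hence $g$ has at most $KR\le Q$ nonzero terms, and $|E|\le Q$. Also $|g_n|\le2\sum_k|h_k|\le10\sqrt{D+1}$. Together with Lemma 5.2, this gives
$$\|\hat g\|_1\le C\sqrt d\,\ell,\qquad\|\hat g\|_2\le\exp(Cd\ell^2). \tag{5}$$

To prove (ii), let $I$ be an interval disjoint from $E$ with more than $Q$ points. Its first $Q$ points split into $K+1$ blocks of length $R$, and $p(\Delta)a$ vanishes on one of them. By $(*)$, $a$ equals a pattern $x$ on that block.

Suppose that $n\in I$ and that $a=x$ on $[n-D,n-1]$. Since $h(0)=1$,
$$g_n=\big(h(\Delta)(a-x)\big)_n=a_n-x_n .$$
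This is an integer of modulus less than $1$, so $a_n=x_n$. By induction, $a=x$ from the block up to the end of $I$.

**6⁰.** To finish (iii), suppose that the distances from $m$ to the points of $E$ meet $J_0\geq1$ dyadic intervals. Keeping one side of $m$ and every second interval, we find $J\ge J_0/4$ points $n_1,\dots,n_J\in E$ on the same side of $m$ with $|n_{j+1}-m|\ge2|n_j-m|>0$. Put
$$T(t)=\sum_j\frac{\overline{g_{n_j}}}{|g_{n_j}|}\,e^{-in_jt},\qquad \rho=2+d\ell^2 .$$
Multiplying $T$ by $e^{imt}$, and conjugating if necessary, brings it to the form in (F2). By Hölder's inequality, interpolation between $L_1$ and $L_2$, and (5),
$$J\le\frac1{2\pi}\int_{\mathbf T}\hat g\,T\le\|\hat g\|_1^{1-2/\rho}\,\|\hat g\|_2^{2/\rho}\,\|T\|_\rho\le C\sqrt d\,\ell\,\sqrt{\rho J}.$$
Therefore $J\le Cd^2\ell^4$. ∎

### 5.2. Choice of a scale

In the rest of the paper we argue by contradiction. We assume that $a\in\mathcal A_N$ and
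$$\operatorname{sc}(a)\le d:=\lfloor c_0\sqrt\Lambda\,\ell^{-5/2}\rfloor ,$$
where $c_0\in(0,1]$ is a small absolute constant, fixed in the next proof. Proposition 5.1 applies, and $Q\le\exp(C\sqrt\Lambda)$. We keep its notation and write $F=\hat a$.

**Lemma 5.3.** *For every $m\in\mathbf Z$ there is a number $X\in[Q^2,N^{1/3}]$ with the following properties.*

*(a) There are patterns $x,x^+,x^-$ such that, whenever $X/\Lambda\le n\le X\Lambda$,*
$$a_n=x_n,\qquad a_{m+n}=x^+_n,\qquad a_{m-n}=x^-_{-n}.$$

*(b) For every $\omega\in\Omega$, the function $F$ does not change sign in $[\omega+1/X,\ \omega+2/X]$.*

*Proof.* The interval $[Q^2,N^{1/3}]$ contains at least $\Lambda/4$ powers of two. Discard a power $X$ if some point of $E$ has its distance from $0$ or from $m$ in $[X/(2\Lambda),2X\Lambda]$. Each occupied dyadic interval causes $O(\ell)$ powers to be discarded. By Proposition 5.1(iii), we lose at most $Cd^2\ell^5$ powers.

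Next discard the powers that violate (b). A given sign change and a given $\omega$ account for at most two of them, so we lose at most $2dL$ more.

The total loss is at most $Cc_0^2\Lambda$, which is less than $\Lambda/4$ for small $c_0$. Take a remaining $X$. Since $X/(2\Lambda)\ge Q+1$, property (a) follows from Proposition 5.1(ii). ∎

The ranges in (a) contain more than $Q$ integers. Hence each of the three patterns takes only values that $a$ takes on the corresponding range. We write $\gamma,\gamma^+,\gamma^-$ for the coefficients of $x,x^+,x^-$ in Proposition 5.1(i). All of them are bounded by $2$.

Fix a smooth function $\psi\ge0$ supported in $[1,2]$ with $\int\psi(u)u^{-1}du=1$, and put $\Psi(y)=\int\psi(u)e^{iuy}du$. Then $\Psi(-y)=\overline{\Psi(y)}$, and $|\Psi(y)|+|\Psi'(y)|\le C(1+|y|)^{-2}$. Moreover,
$$\int_0^\infty\Psi(y)\,dy=\lim_{Y\to\infty}\int\psi(u)\,\frac{e^{iuY}-1}{iu}\,du=i .$$
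For $\omega\in\Omega$ and $k\in\mathbf Z$, define
$$I_\omega(k)=\int_{\mathbf R}F(\omega+u)\,\psi(Xu)\,e^{-ik(\omega+u)}\,du=\frac1X\sum_na_{k+n}\,e^{in\omega}\,\Psi(n/X). \tag{6}$$
By (b), the measure $F(\omega+u)\psi(Xu)\,du$ has constant sign. Consequently,
$$|I_\omega(k)|\le|I_\omega(0)|\qquad\text{for all }k. \tag{7}$$

**Lemma 5.4.** *For every $\omega\in\Omega$,*
$$I_\omega(0)=-2\operatorname{Im}\gamma(\omega)+O(1/\Lambda),\qquad I_\omega(m)=i\big[\gamma^+(\omega)-\gamma^-(\omega)\big]+O(1/\Lambda).$$

*Proof.* For any sequence bounded by $2$, the terms of the sum in (6) with $|n|<X/\Lambda$ or $|n|>X\Lambda$ contribute $O(1/\Lambda)$. For $k=m$ we may therefore replace the part $n>0$ of the sum by
$$\sum_{\omega'\in\Omega}\gamma^+(\omega')\cdot\frac1X\sum_{n>0}e^{in(\omega-\omega')}\,\Psi(n/X).$$
For $\omega'=\omega$, the inner expression is a Riemann sum and equals $i+O(1/X)$. For $\omega'\ne\omega$, the partial sums of $e^{in(\omega-\omega')}$ are $O(\Lambda^2)$, and summation by parts gives $O(\Lambda^2/X)$. Since $|\Omega|\le\sqrt\Lambda$ and $X\ge\Lambda^4$, the total is $i\gamma^+(\omega)+O(1/\Lambda)$.

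In the same way, the part $n<0$ equals $-i\gamma^-(\omega)+O(1/\Lambda)$.

For $k=0$, the part $n>0$ equals $i\gamma(\omega)+O(1/\Lambda)$. Since $a$ is even, the part $n<0$ is its complex conjugate. ∎

### 5.3. Proof of Theorem 3.1

Let $a\ge0$. We find a point $m$ with the zero pattern on its left and a nonzero pattern on its right.

**1⁰.** At least $N-Q$ points of the support of $a$ lie outside $E$. They are covered by at most $Q+1$ finite intervals disjoint from $E$. One of these intervals contains at least $(N-Q)/(Q+1)\ge Q+3\sqrt N$ points of the support.

By Proposition 5.1(ii), $a$ coincides with a nonzero pattern on an interval $[n_0,n_1]$ with $n_1-n_0\ge2\sqrt N$. On this interval, any $L$ consecutive terms of $a$ have sum at least $1$.

**2⁰.** Put
$$H(n)=\sum_{k\le n}a_k-\frac n{2L}.$$
Since $H(n)\to+\infty$ as $n\to-\infty$, there is a point $m$ that minimizes $H$ over $n\le n_1$. For $n_0+L\le n\le n_1$ we have $H(n)\ge H(n-L)+1/2$. Hence $m<n_0+L$, and so $n_1-m\ge\sqrt N$. The minimality of $H(m)$ now gives
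$$\sum_{0\le n<k}a_{m-n}\ \le\ \frac k{2L}\ \le\ \sum_{0<n\le k}a_{m+n},\qquad1\le k\le\sqrt N. \tag{8}$$

**3⁰.** Apply Lemma 5.3 with this $m$, and take $k=\lfloor X\Lambda\rfloor\le\sqrt N$. The patterns $x^\pm$ are nonnegative.

If $x^+$ were zero, the right-hand sum in (8) would be at most $2X/\Lambda<k/(2L)$. If $x^-$ were nonzero, the left-hand sum would be at least $\lfloor0.9k/L\rfloor>k/(2L)$. Both contradict (8), so $x^-=0$ and $x^+\ne0$.

The coefficient at $\omega=0$ is the mean value of a pattern. Thus $\gamma^-(0)=0$ and $\gamma^+(0)\ge1/L$, while $\gamma(0)$ is real. By Lemma 5.4 and (7),
$$\frac1L-O(1/\Lambda)\le|I_0(m)|\le|I_0(0)|=O(1/\Lambda).$$
This is impossible for large $N$, because $L\le\sqrt\Lambda$. ∎

### 5.4. Proof of Theorem 3.2

**1⁰.** Apply Lemma 5.3 with $m=N$. Then $x^+=0$, while $x$ and $x^-$ take only the values $\pm1$. By Parseval's identity,
$$\sum_{\omega\in\Omega}|\gamma(\omega)|^2=\sum_{\omega\in\Omega}|\gamma^-(\omega)|^2=1 .$$
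Also $\sum_\omega\operatorname{Re}\gamma(\omega)=x_0=\pm1$. By the Cauchy–Schwarz inequality, $\sum_\omega(\operatorname{Re}\gamma(\omega))^2\ge1/L$. Hence
$$\Big(\sum_{\omega\in\Omega}(\operatorname{Im}\gamma(\omega))^2\Big)^{1/2}\le1-\frac1{2L}. \tag{9}$$

**2⁰.** At $k=N$ we can gain a factor of two in (7). Fix $\omega\in\Omega$, and let $\sigma=\pm1$ be such that $\sigma F(\omega+u)\psi(Xu)\,du$ is a nonnegative measure. Put $M=\lceil\Lambda\rceil$. Integrate against this measure the nonnegative Fejér kernel
$$\sum_{|j|<M}\Big(1-\frac{|j|}M\Big)e^{ij(\alpha-N(\omega+u))},$$
with $\alpha$ chosen so that $\sigma e^{i\alpha}I_\omega(N)=-|I_\omega(N)|$. Since $I_\omega(-k)=\overline{I_\omega(k)}$, we obtain
$$2\Big(1-\frac1M\Big)|I_\omega(N)|\le|I_\omega(0)|+2\sum_{2\le j<M}|I_\omega(jN)| .$$
For $k=jN$ with $j\ge2$, only terms with $|n|\ge N$ occur in (6). So $|I_\omega(jN)|\le CX/N\le CN^{-2/3}$. Lemma 5.4 now gives
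$$|\gamma^-(\omega)|\le|\operatorname{Im}\gamma(\omega)|+O(1/\Lambda).$$

**3⁰.** Take Euclidean norms over $\omega\in\Omega$ and use (9). This yields
$$1\le1-\frac1{2L}+O\big(\sqrt L/\Lambda\big),$$
that is, $L^{3/2}\ge c\Lambda$. For large $N$ this contradicts $L\le\sqrt\Lambda$. ∎

## Appendix: Proof of Lemma 5.1

We follow the construction in the Appendix of [7]. The averaging performed there is not needed for our purpose. Put
$$\varrho=\frac\nu{\nu+1},\qquad k=\lceil(\nu+1)\ln(2\nu)\rceil ,$$
so that $\varrho^k\le e^{-k/(\nu+1)}\le1/(2\nu)$. The polynomial
$$f(\zeta)=(1-\zeta)\sum_{j=0}^{k-1}(\varrho\zeta)^j=\frac{1-\zeta}{1-\varrho\zeta}\,\big(1-(\varrho\zeta)^k\big)$$
has degree $k$, with $f(0)=1$ and $f(1)=0$. For $|\zeta|=1$,
$$|1-\varrho\zeta|^2=(1-\varrho)^2+\varrho|1-\zeta|^2\ge\varrho^2|1-\zeta|^2 .$$
Hence $\|f\|_\infty\le(1+1/\nu)(1+1/(2\nu))$.

If $\zeta_1,\dots,\zeta_\nu$ are the given points, set $h(\zeta)=\prod_jf(\zeta/\zeta_j)$. This polynomial vanishes at every $\zeta_j$, has degree $\nu k$, and satisfies $h(0)=1$ and $\|h\|_\infty\le e^{3/2}<5$. ∎
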